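# A gap above $8\pi$ in the area spectrum of the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** The areas of closed minimal surfaces in the round three-sphere have their first accumulation point at $8\pi$, where the genus tends to infinity. We prove that this level is approached only from below: there is $\varepsilon_0>0$ such that no closed minimal surface, of any genus and embedded or not, has area in $(8\pi,8\pi+\varepsilon_0)$. This follows from a one-sided estimate for stationary varifolds near a sum of two great spheres, which holds whatever the number, size and shape of the necks. We also obtain a gap in the Li–Yau inequality for minimal surfaces and a density gap for minimal cones in $\mathbb R^4$.

## 1. Introduction

Let $S^3\subset\mathbb R^4$ be the unit sphere. We study the areas of closed minimal surfaces in $S^3$ without any restriction on the genus, so it is convenient to work in a class that is closed under limits. We call a stationary integral $2$-varifold $\Sigma$ a *minimal cycle* if its associated flat chain mod $2$ has no boundary. Every closed minimal surface, possibly immersed, branched or non-orientable, is a minimal cycle. By a theorem of White [Wh], so is every varifold limit of minimal cycles. We write $|\Sigma|$ for the mass and consider the area spectrum
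$$\mathcal A:=\{|\Sigma| : \Sigma\neq0 \text{ a minimal cycle in } S^3\}.$$

The following facts about the bottom of $\mathcal A$ are known.

- Its two smallest elements are $4\pi$ and $2\pi^2$, by the work of Marques and Neves [MN].
- It has no accumulation point below $8\pi$. This follows from Allard's regularity theorem [All] and Simon's Łojasiewicz inequality [Si1].
- The areas of Lawson's surfaces $\xi_{1,g}$ [La] are less than $8\pi$ and tend to $8\pi$, see [Ku, KLS].

The level $8\pi$ is thus the first one at which compactness fails. Here a sequence can converge to a *pair*, by which we mean a sum of two possibly equal great spheres, while an unbounded number of necks collapse. The Łojasiewicz inequality says nothing about such sequences, and to our knowledge it was open whether their areas can decrease to $8\pi$. We show that they cannot.

**Theorem 1.1.** *There is $\varepsilon_0>0$ such that $\mathcal A\cap(8\pi,8\pi+\varepsilon_0)=\emptyset$. Hence the elements of $\mathcal A$ below $8\pi+\varepsilon_0$ are $8\pi$ and a strictly increasing sequence that converges to $8\pi$.*

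Equivalently, no three-dimensional stationary integral cone in $\mathbb R^4$ which is a cycle mod $2$ has density in $(2,2+\varepsilon_0/4\pi)$. The theorem also improves the bound of Li and Yau [LY], according to which a minimal surface that is not embedded has area at least $8\pi$.

**Corollary 1.2.** *A closed minimal surface in $S^3$ with a self-intersection or a branch point is either totally geodesic or has area at least $8\pi+\varepsilon_0$.*

Both statements come from the following local result.

**Theorem 1.3.** *Every minimal cycle that is sufficiently close to a pair, in the sense of varifolds, is either a pair or has area strictly less than $8\pi$.*

Many minimal surfaces near pairs have been constructed. Besides Lawson's surfaces there are the doublings of the equator of Kapouleas [Ka] and Kapouleas–McGrath [KM], and the surfaces of Karpukhin, Kusner, McGrath and Stern [KKMS]; see also Chu–Stern [CS] for doublings in other manifolds. In these works the area is estimated using the construction, either through the catenoidal shape of the necks or through symmetry and an eigenvalue problem. The areas of certain surfaces of high genus are compared with those of Lawson's surfaces in [W], and area gaps that depend on the codimension are obtained in [WX]. Theorem 1.3 requires no symmetry, no embeddedness and no information on the necks.

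It is also not covered by the regularity theory at points of density two. Simon's work on cylindrical tangent cones [Si2] assumes that the singular set has no gaps, and the results of Becker-Kahn, Minter and Wickramasekera [BMW] assume a topological condition. Both hypotheses rule out the necks that we have to deal with. Our constant $\varepsilon_0$ comes from compactness arguments and is not explicit.

**Outline of the paper.** We never classify the necks. Instead we identify variations of the area in which their contribution has a sign and dominates all errors. Near a doubled equator we first dilate around isolated clusters of necks, which shows that large necks lower the area. If there are no large necks, the surface is very close to two great spheres that cross along a circle. We then dilate away from this circle, using a spherical version of an identity from [Si2], and find that the remaining necks lower the area as well. The same identity handles transversal pairs.

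Section 2 constructs two Lipschitz graphs that approximate the surface, following Almgren [Alm]. We state the key lemmas in Section 3 and deduce the main results in Section 4. The lemmas are proved in Sections 5–7.

## 2. Construction of the approximating graphs

### 2.1. Preliminaries

We write $\int_\Sigma$ for integration against the mass measure, $\nu$ for the unit normal in $S^3$ and $\nabla^\Sigma$ for the tangential gradient. Stationarity gives
$$\int_\Sigma\nabla^\Sigma\ell\cdot\nabla^\Sigma\varphi=2\int_\Sigma\ell\varphi \tag{2.1}$$
for linear functions $\ell$ and Lipschitz functions $\varphi$. We use the compactness and regularity theorems of [All] throughout. By the monotonicity formula for the cone over $\Sigma$, all densities of $\Sigma$ are at most $|\Sigma|/4\pi$. Moreover, every blow-up limit in $\mathbb R^3$ of a sequence with $|\Sigma_j|\to8\pi$ is a minimal cycle with area ratios at most $2$.

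**Lemma 2.1.**
(a) *A minimal cycle in $\mathbb R^3$ with area ratios at most $2$, whose normal is almost everywhere orthogonal to a fixed non-zero vector, is a sum of at most two planes.*

(b) *A minimal cycle in $S^3$ of area at most $8\pi$ is a pair or a smooth embedded surface of multiplicity one.*

*Proof.* The tangent cones of a one-dimensional stationary cycle mod $2$ consist of an even number of rays. Its densities are hence integers, and its points of density one are regular.

In (a) the varifold is a cylinder over such a cycle. If this cycle has a point of density $2$, then by monotonicity it consists of four rays whose directions sum to zero, so of two lines. Otherwise it consists of disjoint lines.

For (b), let $C\subset \mathbb R^3$ be a tangent cone. If its link has a point of density $2$, then $C$ has density $2$ and is a cylinder, so a sum of two planes. Otherwise the link is a single great circle of multiplicity one. If the first case occurs at some point $x$, then equality holds in the monotonicity formula and the cone over $\Sigma$ is $\mathbb Rx\times C$. If it never occurs, Allard's theorem applies everywhere. $\square$

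From now on $\Sigma=\Sigma_j$ is a sequence of minimal cycles that converges to a pair $V_\infty$. We drop the index, pass to subsequences freely and make all statements for large $j$. Constants do not depend on $j$.

### 2.2. The graphs

In the rest of this section $V_\infty$ is a doubled great sphere. We rotate $\Sigma$ so that $E:=\int_\Sigma x_4^2$ is as small as possible, and assume that $E>0$. Then $E\to0$ and
$$\int_\Sigma x_4x_i=0\quad(i\le3),\qquad \int_\Sigma|\nabla^\Sigma x_4|^2=2E,\qquad \sup_\Sigma x_4^2\le CE, \tag{2.2}$$
by minimality of $E$, by (2.1) and by the mean value inequality.

We write $x=(p,t)/\sqrt{1+t^2}$ with $p\in S^2$ and set $\Pi(x):=p$. Discs in $S^2$ are denoted by $B_r(p)$. Let $\mathfrak e$ be the push-forward under $\Pi$ of the measure $|\nabla^\Sigma x_4|^2\,\Sigma$. For $\lambda>0$ put
$$K_\lambda:=\{p:\mathfrak e(B_r(p))\le\lambda r^2\text{ for all }r>0\},\qquad \mathcal S_\lambda:=\{x\in\Sigma:|\nabla^\Sigma x_4|^2\ge\lambda/10\}.$$
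For $p\notin K_\lambda$ let $r_\lambda(p)$ be the supremum of the radii that violate this bound. At that radius equality holds.

**Lemma 2.2.** *For every small $\delta>0$ there is $\lambda_0>0$ such that the following holds for each $\lambda\le\lambda_0$.*

(a) *Suppose that $r\le\frac1{10}$ and $\mathfrak e(B_R(p))\le\lambda R^2$ for all $R\ge r$. Then there are $h_1\le h_2$ such that, over $B_{10r}(p)$, the support of $\Sigma$ lies within $\delta r$ of $\{t=h_1\}\cup\{t=h_2\}$. After rescaling by $1/r$, this part of $\Sigma$ is $\delta$-close as a varifold to the sum of these two surfaces.*

(b) *There are functions $f_1\le f_2$ on $S^2$ with $\operatorname{Lip}f_i\le C\delta$ and $|f_i|\le C\sqrt E$ such that, over $K_\lambda$, $\Sigma$ is the sum of the graphs $t=f_i(p)$.*

(c) *For $p\notin K_\lambda$ and $r=r_\lambda(p)$, the mass of $\Sigma$ over $B_{5r}(p)$ is at most $Cr^2$, and the mass of $\mathcal S_\lambda$ over $B_r(p)$ is at least $\lambda r^2/4$.*

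*Proof.* For $r$ bounded from below, (a) holds with $h_1=h_2=0$. It thus suffices to show that, for small $r$ and $\lambda$, the statement at scale $2r$ implies the statement at scale $r$. Otherwise we rescale counterexamples with $r,\lambda\to0$ around the two heights. The limits are stationary and have horizontal tangent planes, so they are sums of horizontal discs with integer multiplicities. The total multiplicity is $2$ by the statement at scale $2r$, which is a contradiction.

For $p\in K_\lambda$ the heights change by at most $C\delta r$ between the scales $2r$ and $r$. They hence converge to numbers $f_i(p)$ as $r\to0$. Comparing two points at the scale of their distance gives the Lipschitz bound on $K_\lambda$, and we extend to obtain (b).

Finally, (a) bounds the mass over $B_{5r}(p)$, and bounds the mass over $B_r(p)$ by $7r^2$. As $\mathfrak e(B_r(p))=\lambda r^2$, this yields (c). $\square$

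We fix a sufficiently small universal $\delta$, take $\lambda=\lambda_0$ and write $K=K_\lambda$. We set
$$u:=\tfrac12(f_2-f_1),\qquad m:=\tfrac12(f_1+f_2),\qquad w:=u^2,\qquad \omega:=\nabla u\otimes\nabla u-\tfrac12|\nabla u|^2I,$$
where $I$ is the metric of $S^2$, and $\Lambda:=|\nabla f_1|+|\nabla f_2|+\sqrt E$. The necks are measured by
$$\mathfrak b(A):=|A\setminus K|+|\Sigma\cap\Pi^{-1}(A\setminus K)|,\qquad \mathfrak b^*:=\mathfrak b+\Lambda^3\,dp.$$
We denote the total masses by $b$ and $b^*$. Part (c) and Vitali's covering lemma give
$$\mathfrak b(A)\le C\,\Big|\mathcal S_\lambda\cap\Pi^{-1}\Big(\bigcup_{p\in A\setminus K}B_{r_\lambda(p)}(p)\Big)\Big|. \tag{2.3}$$
In particular $b$, $\int\Lambda^2$ and $b^*$ are bounded by $CE$.

### 2.3. The equations

A graph $t=f(p)$ has area $\int F(f,\nabla f)\,dp$, where
$$F(t,\xi)=(1+t^2)^{-3/2}(1+t^2+|\xi|^2)^{1/2}=1+\tfrac12|\xi|^2-t^2+O(t^4+|\xi|^4).$$
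The first variation of $\Sigma$ along a vector field $X(p)$ has the form $\int\nabla X:d\sigma$ for a symmetric tensor valued measure $\sigma$ on $S^2$. A graph contributes $(FI-F_\xi\otimes\xi)\,dp$ to $\sigma$. Varying along $X(p)$, $\varphi(p)\partial_t$ and $t\varphi(p)\partial_t$, we obtain
$$\operatorname{div}\sigma=0,\qquad \sigma=\big[(2-2w)I-2\omega+R_1\big]dp+O(\mathfrak b), \tag{2.4}$$
$$\Delta m+2m=\operatorname{div}k_1+k_2,\qquad \int m\,p\,dp=k_3(S^2), \tag{2.5}$$
$$\Delta w+4w-2|\nabla u|^2=\operatorname{div}\big(R_2+O(\mathfrak b)\big)+R_3+O(\mathfrak b). \tag{2.6}$$
The second part of (2.5) comes from (2.2). The $R_i$ are functions of $(f_1,f_2,\nabla f_1,\nabla f_2)$ that collect the remaining terms. We have $|R_1|\le C(m^2+|\nabla m|^2+\Lambda^4)$, and the trace-free part satisfies $|R_1^\circ|\le C(|\nabla m|^2+\Lambda^4)$. As $F$ is even, the nonlinear terms of the two sheets cancel in (2.5) when $m=0$. So $k=(k_1,k_2,k_3)$ satisfies
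$$|k|\le C\Lambda^2(|m|+|\nabla m|)\,dp+C\mathfrak b\le C\mathfrak b^*. \tag{2.7}$$

We also define
$$\Theta:=\tfrac12\operatorname{tr}\sigma-(2-f_1^2-f_2^2)\,dp,\qquad\text{so that}\quad|\Theta|\le C\mathfrak b^*.$$
The divergence is elliptic and injective on trace-free symmetric tensors on $S^2$. Hence (2.4) and (2.5) give
$$\sigma^\circ=\mathcal T\big(\Theta-f_1^2-f_2^2\big),\qquad m(p)=\int G(p,p')\,dk(p'). \tag{2.8}$$
Here $\mathcal T$ and $k\mapsto\nabla m$ are pseudodifferential operators of order zero, and $|\nabla_p^iG|\le C\operatorname{dist}(p,p')^{-1-i}$. The leading singularity of the kernel of $\mathcal T$ is the trace-free solution of $\operatorname{div}S=-\nabla\delta_0$ in the plane. In polar coordinates $(\varrho,\theta)$ it is
$$S=\frac{e_\varrho\otimes e_\varrho-e_\theta\otimes e_\theta}{\pi\varrho^2}. \tag{2.9}$$
Operators of order zero are bounded on $L^q$ for $1<q<\infty$ and on Hölder spaces, and they map finite measures to weak $L^1$ [St]. In pointwise statements we identify a measure such as $\sigma^\circ$ with the density of its absolutely continuous part.

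**Lemma 2.3.** $|\Sigma|-8\pi=\Theta(S^2)+O(E^2)$.

*Proof.* With $h=\arctan t$, the measure $\operatorname{tr}\sigma$ is the push-forward of $(2-|\nabla^\Sigma h|^2)\Sigma$. By (2.2), both $\frac12\int_\Sigma|\nabla^\Sigma h|^2$ and $\int(f_1^2+f_2^2)$ equal $E+O(E^2)$. $\square$

## 3. Key lemmas

We set
$$\zeta:=(0,0,x_3,x_4),\qquad Y:=(-x_2,x_1,0,0),\qquad \nu_\zeta:=\nu\cdot\zeta,\qquad\nu_Y:=\nu\cdot Y,$$
and let $\Gamma$ be the great circle $\{\zeta=0\}$. The quantity
$$\mathcal N:=\int_{\Sigma\cap\{|\zeta|\le1/4\}}\nu_Y^2$$
measures how far $\Sigma$ is from being invariant under rotation along $\Gamma$. If a pair $V$ is the sum of four hemispheres bounded by $\Gamma$, we say that $\Sigma$ is *$\varepsilon_1$-graphical over $V$* if in $\{|\zeta|\ge\frac15\}$ it is the sum of four normal graphs over these hemispheres, with $C^1$ norms at most $\varepsilon_1$.

The first lemma holds uniformly in the angle between the two spheres.

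**Lemma 3.1.** *If $\Sigma$ is $\varepsilon_1$-graphical over $V$ and $\varepsilon_1$ is small, then*
$$|\Sigma|-8\pi+\mathcal N\le C\varepsilon_1^2+C\int_\Sigma\nu_\zeta^2 .$$

For transversal pairs we combine it with the following statement.

**Lemma 3.2.** *Let $V_\infty$ consist of two distinct spheres. Let $V\to V_\infty$ be pairs whose spheres meet along $\Gamma$, and suppose that $\varepsilon^2:=\int_\Sigma\operatorname{dist}^2(x,V)>0$. Then $\Sigma$ is $C\varepsilon$-graphical over $V$ and $\int_\Sigma\nu_\zeta^2\le C\varepsilon^2$. If in addition $\mathcal N\le C\varepsilon^2$, then there are pairs $V'$ with $\int_\Sigma\operatorname{dist}^2(x,V')=o(\varepsilon^2)$.*

In the remaining three lemmas $V_\infty$ is a doubled great sphere, $E>0$ and $|\Sigma|\ge8\pi$. The first of them excludes large necks.

**Lemma 3.3.** *There is $\gamma>0$ such that $b^*\le E^{1+\gamma}$ along a subsequence.*

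Along this subsequence, the distance from $\Sigma$ to a suitable pair is controlled by the necks.

**Lemma 3.4.** *After a rotation of the first three coordinates there are $\alpha>0$ such that the pairs $V=\{x_4=\alpha x_3\}+\{x_4=-\alpha x_3\}$ have the following properties.*

(a) *If $b=0$, then $\Sigma=V$.*

(b) *If $b>0$, then $\Sigma$ is $\varepsilon_1$-graphical over $V$ with $\varepsilon_1^2+\int_\Sigma\nu_\zeta^2=o(b)$.*

(c) *For each $\eta>0$ we have $|\{\Lambda\ge\eta\}|\le C_\eta b$. This set and $S^2\setminus K$ lie at distance $o(1)$ from $\Gamma$.*

Conversely, necks cannot be invariant along $\Gamma$.

**Lemma 3.5.** *In the coordinates of Lemma 3.4 we have $b\le C\mathcal N$.*

## 4. Proof of the main theorems

*Proof of Theorem 1.3.* If the theorem is false, there are minimal cycles $\Sigma$ with $|\Sigma|\ge8\pi$ which are not pairs and converge to a pair $V_\infty$.

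**Case 1: $V_\infty$ consists of two distinct spheres.** We choose the pair $V$ that minimises $\varepsilon^2=\int_\Sigma\operatorname{dist}^2(x,V)$, and rotate so that its spheres meet along $\Gamma$. We have $\varepsilon>0$, as otherwise the constancy theorem gives $\Sigma=V$. Lemma 3.1 and the first part of Lemma 3.2 yield $\mathcal N\le C\varepsilon^2$. The second part of Lemma 3.2 then contradicts the choice of $V$.

**Case 2: $V_\infty$ is a doubled sphere.** As $\Sigma$ is not a pair, we have $E>0$, and $b>0$ by Lemma 3.4(a). Lemmas 3.1 and 3.4(b) give $\mathcal N=o(b)$, which contradicts Lemma 3.5. $\square$

*Proof of Theorem 1.1 and Corollary 1.2.* Let $\Sigma_j$ be minimal cycles with distinct areas that converge to a number $a\le8\pi$. A subsequence converges to a minimal cycle of area $a$. Suppose that this limit is smooth with multiplicity one. Then the convergence is smooth, and the Łojasiewicz inequality [Si1, Theorem 3] for the area functional forces $|\Sigma_j|=a$ for large $j$, which is impossible. By Lemma 2.1(b) the limit is therefore a pair. So $a=8\pi$, and Theorem 1.3 gives $|\Sigma_j|<8\pi$ for large $j$ in the subsequence. Together with Lawson's examples this proves Theorem 1.1.

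A surface as in Corollary 1.2 has a point of density at least $2$. By Lemma 2.1(b) it is a pair or has area greater than $8\pi$, and in the second case Theorem 1.1 applies. $\square$

## 5. Variations of the area

### 5.1. Dilation away from a circle

*Proof of Lemma 3.1.* Write $r=|\zeta|$. Let $\chi(r)\in[0,1]$ be a smooth cut-off function which is $1$ for $r\le\frac14$ and $0$ for $r\ge\frac12$, and put $\psi=\chi/(1-r^2)$. We add the identities (2.1) for $\ell=x_a$, $\varphi=\psi x_a$ and $a=3,4$. Since $\nu\cdot x=0$, we have
$$|\nabla^\Sigma x_3|^2+|\nabla^\Sigma x_4|^2=1-r^2+\frac{\nu_Y^2+\nu_\zeta^2}{1-r^2},\qquad r^2|\nabla^\Sigma r|^2=r^2-r^4-\nu_\zeta^2 .$$
This gives
$$\int_\Sigma\Big[(r\chi)'+\psi\,\frac{\nu_Y^2+\nu_\zeta^2}{1-r^2}-\frac{\psi'}{r}\,\nu_\zeta^2\Big]=0,$$
and hence
$$|\Sigma|+\mathcal N\le\int_\Sigma\big(1-(r\chi)'\big)+C\int_\Sigma\nu_\zeta^2 .$$
The function $1-(r\chi)'$ vanishes for $r\le\frac14$, and its integral over $V$ is $8\pi$. It is invariant under reflection in each sphere of $V$. Its integral over each of the four graphs is therefore an even functional of the graph function, and so its integral over $\Sigma$ is $8\pi+O(\varepsilon_1^2)$. $\square$

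### 5.2. Flat points

For $0<s\le\frac1{10}$ we call $p\in S^2$ *$(s,\eta)$-flat* if $\mathfrak b^*(B_R(p))\le\eta^3R^2$ for all $R\ge s$.

**Lemma 5.1.** *Let $\eta$ be small. At every $(s,\eta)$-flat point $p$ one of the following holds.*

(i) *$u(p)\le Cs$, and $|t-m(p)|\le Cs$ on the part of $\Sigma$ over $B_s(p)$.*

(ii) *$B_s(p)\subset K$, and on this disc $f_1<f_2$ are smooth solutions of the minimal surface equation with $\Lambda\le C\eta$.*

*Furthermore, let $A$ be a Borel set of $(s,\eta)$-flat points on which $|m-h|\le Cs$ for a constant $h$. Let $\chi:S^2\to[0,1]$ be Lipschitz and equal to $1$ on the $s$-neighbourhood of $A$. Then*
$$\mathfrak b^*(A)\le Cs\int_\Sigma\big(|\nabla^\Sigma x_4\cdot\nabla^\Sigma\chi|+\chi|x_4|\big)+\int_{A\cap\{\Lambda\le C\eta\}}\Lambda^3 . \tag{5.1}$$

*Proof.* Flatness gives $\sqrt E\le C\eta$ and, by Hölder's inequality, $\mathfrak e(B_R(p))\le C\eta^2R^2$ for $R\ge s$. So Lemma 2.2(a) applies at scale $s$. The disc $B_s(p)$ meets $K$, and hence $|f_i(p)-h_i|\le Cs$. If $h_2-h_1\le s$ we obtain (i). Otherwise Allard's theorem applies to each sheet. It bounds the gradients on $B_{2s}(p)$ by $C\eta$, which gives (ii).

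Points of type (ii), and all points with $\Lambda\le C\eta$ that lie in $K$, are accounted for by the last term in (5.1). If $p\notin K$ is flat, then $r_\lambda(p)\le s$. By (2.3) and (i), the remaining part of $\mathfrak b^*(A)$ is thus at most
$$C\int_{\Sigma\cap\{|t-h|\le Cs\}}\chi\,|\nabla^\Sigma x_4|^2 .$$
We estimate this by (2.1) with $\ell=x_4$ and $\varphi=\chi\,T(x_4)$. Here $T$ is non-decreasing, $|T|\le Cs$, and $T'=1$ on the values that $x_4$ takes in this slab. $\square$

Since $m$ is $1$-Lipschitz, $m(p)$ differs by at most $s$ from its average over $B_s(p)$. So (2.7) and (2.8) give
$$|m(p)|\le s+C\int\frac{d\mathfrak b^*(p')}{\operatorname{dist}(p,p')+s}. \tag{5.2}$$

### 5.3. Dilation around a cluster of necks

*Proof of Lemma 3.3.* If the lemma fails, there are $\gamma=\gamma_j\to0$ with $b^*\ge E^{1+\gamma}$. Increasing $\gamma$, we may assume that $E^\gamma\to0$. We show that $\Theta(S^2)\le-cb^*$ for some $c>0$. This contradicts Lemma 2.3 and $|\Sigma|\ge8\pi$.

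**Step 1: light points.** Let $D:=E^{1/2-2\gamma}$. We call $p$ *light* if $\mathfrak b^*(B_D(p))\le E^{1+8\gamma}$, and *heavy* otherwise. A light point is $(s,\eta)$-flat for $s=E^{1/2+2\gamma}$ and $\eta^3=CE^{4\gamma}$. By (5.2) it satisfies
$$|m(p)|\le s+CE^{1+8\gamma}/s+CE/D\le Cs.$$
So (5.1) with $\chi\equiv1$ shows that the set of light points has $\mathfrak b^*$-measure at most
$$Cs\sqrt E+C\eta E=o(b^*).$$

**Step 2: choice of scale.** Let $\kappa:=100\gamma$. For a heavy point $p$ we choose $r\ge D$ to maximise $\mathfrak b^*(B_r(p))\,r^{-\kappa}$, using closed discs, and put $\beta:=\mathfrak b^*(B_r(p))$. Then
$$\mathfrak b^*(B_R(p))\le\beta(R/r)^\kappa\ \text{ for }R\ge r,\qquad \beta\ge E^{1+8\gamma},\qquad \beta/r^2\to0,\qquad r\le E^{1/3}. \tag{5.3}$$
The last bound follows from $(r/D)^\kappa\le CE^{-8\gamma}\le E^{-9\gamma}$.

**Step 3: the sign of a cluster.** We claim that $\Theta(B_r(p))\le-c\beta$ for all heavy points, with a uniform $c>0$. Otherwise there are heavy points with $\Theta(B_r(p))/\beta\to c_0\ge0$. We choose $M\to\infty$ so slowly that $M^\kappa\to1$ and $R:=Mr\le E^{3/10}$. All discs in this step are centred at $p$.

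We split $\Theta$ and $k$ into their parts on $B_r$, on $B_{MR}\setminus B_r$ and outside $B_{MR}$, and insert these in (2.8). By (5.3), the first parts have mass $O(\beta)$ and the second parts have mass $o(\beta)$. The third parts contribute $o(\beta/R^2)$ to $\sigma^\circ$ and to $\nabla m$ on $B_{2R}$. The term $\mathcal T(f_1^2+f_2^2)$ has $L^2$ norm at most $CE$, so its $L^1$ norm on $B_{2R}$ is at most $CER=o(\beta)$.

Hence $\sigma^\circ$ and $\nabla m$ have weak $L^1$ norm at most $C\beta$ on $B_{2R}$. On $K$, equation (2.4) gives $\Lambda^2\le C(|\sigma^\circ|+|\nabla m|+E)$, and therefore
$$|\{\Lambda>\tau\}\cap B_{2R}|\le C\beta/\tau^2\qquad\text{for all }\tau>0. \tag{5.4}$$

Now we rescale the annulus $B_{2R}\setminus B_R$ to unit size. The same splitting shows that $R^2\beta^{-1}\sigma^\circ\to c_0S$ in measure, with $S$ as in (2.9). Since $\beta/R^2\to0$, the weak bounds also give $R^2\beta^{-1}(|\nabla m|^2+\Lambda^4)\to0$ in measure. So
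$$-2R^2\beta^{-1}\omega\to c_0S\quad\text{in measure}.$$
As $c_0\ge0$, this says that $\nabla u$ is asymptotically angular, that is, $R\beta^{-1/2}\partial_\varrho u\to0$ in measure. The bound (5.4) provides uniform integrability, and we conclude that
$$\int_{B_{2R}\setminus B_R}\big(|\partial_\varrho f_1|+|\partial_\varrho f_2|\big)=o(R\sqrt\beta).$$

Let $\chi$ be a radial cut-off function which is $1$ on $B_R$, is supported in $B_{2R}$ and has $|\nabla\chi|\le C/R$. On a graph, $|\nabla^\Sigma x_4\cdot\nabla^\Sigma\chi|\le C|\partial_\varrho f_i|/R$. Thus
$$\int_\Sigma\big(|\nabla^\Sigma x_4\cdot\nabla^\Sigma\chi|+\chi|x_4|\big)\le o(\sqrt\beta)+C\beta/R+C\sqrt E\,R^2=o(\sqrt\beta). \tag{5.5}$$

We fix a large number $L$ and put $s:=L\sqrt\beta$, so that $s\le r$. By (5.3), every point of $B_r$ is $(s,\eta)$-flat with $\eta^3=C/L^2$. We argue as for (5.2), using the gradient bound for $G$ outside $B_{4r}$. This shows that the oscillation of $m$ on $B_r$ is at most
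$$2s+C\beta/s+C\beta/r\le Cs.$$
We may hence apply (5.1) with $A=B_r$. Together with (5.4) and (5.5) it yields
$$\beta\le o(\beta)+C\eta\beta,$$
where the last constant does not depend on $L$. For large $L$ this is a contradiction, and the claim follows.

**Step 4: summation.** Among the discs chosen in Step 2 we select disjoint ones $B_i$, with $\mathfrak b^*$-masses $\beta_i$, such that the discs $5B_i$ cover the heavy points. By (5.3), the heavy points outside $\bigcup B_i$ have $\mathfrak b^*$-measure at most
$$(5^\kappa-1)\sum\beta_i=o(b^*).$$
With Step 1 this gives $\sum\beta_i=(1-o(1))b^*$. Step 3 and $|\Theta|\le C\mathfrak b^*$ now imply $\Theta(S^2)\le-cb^*+o(b^*)$. $\square$

## 6. Estimates near a pair with small angle

We work along the subsequence of Lemma 3.3, and assume that $\gamma\le\frac12$.

### 6.1. Comparison with pairs

For $a\in\mathbb R^3$ with $|a|\le C\sqrt E$ put $u_a:=|a\cdot p|$. The graphs of $\pm u_a$ form a pair. They hence satisfy (2.4)–(2.6) with $m=0$ and $\mathfrak b=0$, and we denote the corresponding quantities by $w_a,\omega_a,R_i^a$. We set
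$$Z:=|\omega-\omega_a|+|\nabla(w-w_a)|+|m|+|\nabla m|,\qquad d:=\|w-w_a\|_{L^2}.$$
Since $|\nabla u|^2=\sqrt2\,|\omega|$, the function $Z$ also bounds $\nabla u\otimes\nabla u-\nabla u_a\otimes\nabla u_a$, and
$$\Lambda\le C(\sqrt Z+\sqrt E). \tag{6.1}$$

Setting $m$ and $\nabla m$ to zero changes $R_i$ by at most $C\Lambda Z$. After this change, $R_i$ is a smooth function of $(w,\nabla w,\nabla u\otimes\nabla u)$ that vanishes to second order. Hence
$$|R_i-R_i^a|\le C\Lambda\,(Z+|w-w_a|). \tag{6.2}$$

**Lemma 6.1.** *For $1<q\le\frac32$ we have $\|Z\|_{L^q}\le C_q(b^{1/q}+d)$.*

*Proof.* We subtract the equations for the pair from (2.4)–(2.6). We then solve (2.4) for $\omega-\omega_a$, (2.5) for $m$ and finally (2.6) for $\nabla(w-w_a)$.

The terms $O(\mathfrak b)$ contribute functions $g$ of weak $L^1$ norm at most $Cb$. As $Z$ is bounded, we may replace $|g|$ by $\min(|g|,C)$, which has $L^q$ norm at most $C_qb^{1/q}$. With (2.7) and (6.2) we find
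$$\|Z\|_{L^q}\le C_q\big(b^{1/q}+d+\|\Lambda Z\|_{L^q}\big).$$
For $q=\frac32$ we absorb the last term, since $\Lambda\le C\delta$. For smaller $q$ we use (6.1) together with
$$\|Z^{3/2}\|_{L^q}\le C\Big(\int Z^{3/2}\Big)^{1/q}\le C(b^{1/q}+d).\qquad\square$$

**Lemma 6.2.** *The functions $u/\sqrt E$ are bounded in a Hölder space and converge uniformly to $|a_0\cdot p|$ for some $a_0\neq0$. On compact subsets of $\{a_0\cdot p\ne0\}$, which lie in $K$, the $f_i$ are smooth solutions of the minimal surface equation with $C^k$ norms $O(\sqrt E)$.*

*Proof.* Lemma 6.1 with $a=0$ and $q=1+\gamma$ bounds $u/\sqrt E$ in $W^{1,2q}$, which embeds in a Hölder space. Let $U$ be a uniform limit. By (5.2) we have $|m|\le C\sqrt{b^*}=o(\sqrt E)$. Lemma 6.1 with $q=\frac32$ gives $\int|\nabla m|^2=o(E)$. So (2.2) implies
$$2\int U^2=1\qquad\text{and}\qquad E^{-1}\int|\nabla u|^2\to1.$$

Every point is flat at a scale $s=C\sqrt{b^*}=o(\sqrt E)$. On compact subsets of $\{U>0\}$, alternative (ii) of Lemma 5.1 must therefore hold. This gives the stated smoothness there, and $\Delta U+2U=0$ on $\{U>0\}$. Testing with $(U-\tau)_+\varphi$ and letting $\tau\to0$, we get
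$$\int\big(|\nabla U|^2-2U^2\big)\varphi+U\nabla U\cdot\nabla\varphi=0 . \tag{6.3}$$
In particular $\int|\nabla U|^2=1$, so $u/\sqrt E\to U$ strongly in $W^{1,2}$. We can hence pass to the limit in (2.4) and obtain
$$\operatorname{div}\big(\nabla U\otimes\nabla U-\tfrac12|\nabla U|^2I+U^2I\big)=0. \tag{6.4}$$
The trace-free part of this tensor is $\mathcal T(U^2)$, which is Hölder continuous. So $|\nabla U|$ is continuous and $U$ is Lipschitz.

We extend $U$ one-homogeneously to $\mathbb R^3$. Then (6.3) and (6.4) are the polar forms of the outer and inner variation identities for the Dirichlet energy. These two identities imply that Almgren's frequency about any point is non-decreasing, and constant only if $U$ is homogeneous about that point; see the proof of [DS, Theorem 3.15].

The function $U$ has a zero $p_0\in S^2$, since $\Delta+2$ has no positive solution on $S^2$. The frequency about $p_0$ tends to $1$ at infinity. It is at least $1$ at every radius, because $U$ is Lipschitz and $U(p_0)=0$. It is hence constant, and $U$ is invariant under translation along $p_0$. So the set $\{U>0\}$ consists of one or two half-spaces on which $U$ is linear. The continuity of $|\nabla U|$ forces $U=|a_0\cdot p|$. $\square$

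We now choose $a$ to minimise $d$, and rotate so that $a=(0,0,\alpha)$ with $\alpha>0$. Then $\alpha/\sqrt E\to|a_0|$, and
$$\int(w-w_a)\,p_3p_i=0\qquad\text{for }i=1,2,3. \tag{6.5}$$

**Lemma 6.3.** *For $1<q\le\frac32$ we have $d+\|Z\|_{L^q}\le C_qb^{1/q}$.*

*Proof.* By Lemma 6.1 it suffices to exclude that $d>0$ and $b^{1/q}=o(d)$. In that case $Z/d$ is bounded in $L^q$. So $(w-w_a)/d$ converges strongly in $L^2$ to a function $\phi$ of norm one, and $(\omega-\omega_a)/d$ converges weakly in $L^q$ to a tensor $\Omega$. By (6.1) and Lemma 6.1, the right hand side of (6.2) has $L^1$ norm $o(d)$. Equations (2.4) and (2.6) thus give
$$\operatorname{div}(\Omega+\phi I)=0,\qquad \Delta\phi\in L^q .$$

Away from $\Gamma=\{p_3=0\}$, the functions $f_2-u_a$ and $f_1+u_a$ solve linear elliptic equations that converge to $\Delta+2$. Their local $L^1$ norms are $O(d/\alpha)$, while that of $m$ is $O(d)$. Hence $\operatorname{sgn}(p_3)\,\alpha(u-u_a)/d$ converges smoothly, away from $\Gamma$, to a solution $v$ of $\Delta v+2v=0$. We have
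$$\phi=2p_3v,\qquad \Omega=\nabla p_3\otimes\nabla v+\nabla v\otimes\nabla p_3-(\nabla p_3\cdot\nabla v)I .$$
As $\Omega\in L^q$, the function $v$ lies in $W^{1,q}$ on each hemisphere. Its two traces on $\Gamma$ are the normal derivatives of $\phi/2$. They agree because $\phi\in W^{2,q}$. So $v\in W^{1,q}(S^2)$ and, in the sense of distributions,
$$0=\operatorname{div}(\Omega+\phi I)=(\Delta v+2v)\nabla p_3 .$$
Thus $v$ solves $\Delta v+2v=0$ on all of $S^2$ and is linear. Now (6.5) gives $\phi=0$, which is a contradiction. $\square$

### 6.2. Proof of Lemma 3.4

If $b=0$, Lemma 6.3 gives $u=u_a$ and $m=0$, which is (a). For $q=\frac32$ it gives $\int Z^{3/2}\le Cb$. Together with (6.1) and Lemma 6.2 this proves (c).

For (b) we choose $\gamma_1>0$ with $E\ge b^{1-2\gamma_1}$. Lemma 6.3 with $q$ close to $1$ gives $d/E\le Cb^{\gamma_1}$. Since $(w-w_a)/E$ is bounded in a Hölder space, interpolation yields $|w-w_a|\le CEb^{\gamma_2}$ for some $\gamma_2>0$. We set
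$$\gamma_3:=\min(\gamma_1/10,\gamma_2/3),\qquad\rho:=b^{\gamma_3},$$
and fix $q>1$ with $1-1/q<\gamma_3/2$. Then $\varepsilon:=b^{1/q}/\alpha$ satisfies $\varepsilon^2\le Cb^{1+\gamma_1}$, so that
$$\rho^{-8}\varepsilon^2=o(b),\qquad \rho^{1/2}b^{1/q}=o(b). \tag{6.6}$$

On $\{|p_3|\ge\rho/2\}$ we have $u\ge c\alpha\rho$, which is much larger than $\sqrt b$. By (6.1) we also have $\mathfrak b^*(B_R)\le Cb+CE^{3/2}R^2$ for every disc. So all points are flat at a scale $C\sqrt b$, and alternative (ii) of Lemma 5.1 holds on this set. There, $f_2-u_a$ and $f_1+u_a$ have $L^1$ norm at most $C\varepsilon/\rho$. Interior estimates bound their $C^1$ norms by $C\rho^{-4}\varepsilon$ on $\{|p_3|\ge\rho\}$, and by $C\varepsilon$ on $\{|p_3|\ge\frac1{10}\}$. As $\nu_\zeta=0$ on $V$, both $\varepsilon_1^2$ and the integral of $\nu_\zeta^2$ over $\{|p_3|\ge\rho\}$ are $o(b)$.

It remains to consider $\{|p_3|\le\rho\}$. Over the complement of $K$ we use $\nu_\zeta^2\le|\zeta|^2=o(1)$, which gives a contribution $o(b)$. On a graph $t=f(p)$ we have $|\nu_\zeta|\le|\mathcal Df|$, where
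$$\mathcal Df:=(1-p_3^2)f-p_3\,\nabla f\cdot\nabla p_3 .$$
The square
$$(\mathcal Du)^2=(1-p_3^2)^2w-(1-p_3^2)\,p_3\,\nabla w\cdot\nabla p_3+p_3^2(\nabla u\cdot\nabla p_3)^2$$
is linear in $(w,\nabla w,\nabla u\otimes\nabla u)$ and vanishes for $u=u_a$. Hence
$$\nu_\zeta^2\le C\big(|w-w_a|+\rho Z+m^2\big)$$
over this part of $K$. By Lemma 6.3, the embedding $W^{1,q}\subset L^2$ and (6.6), the integral of the right hand side over $\{|p_3|\le\rho\}$ is at most $C\rho^{1/2}b^{1/q}+Cb^{2/q}=o(b)$. $\square$

### 6.3. Proof of Lemma 3.5

Let $\lambda':=\lambda/20$. Lemma 3.4(c) gives $|\mathcal S_{\lambda'}|\le Cb$. Over $K_{\lambda'}$ we have $|\nabla^\Sigma x_4|^2\le\lambda'$ almost everywhere, so up to a null set $\mathcal S_\lambda$ lies over the complement of $K_{\lambda'}$.

We select disjoint discs $B_i=B_{r_i}(p_i)$, with $r_i=r_{\lambda'}(p_i)$, such that $\mathcal S_\lambda$ lies over $\bigcup5B_i$ up to a null set. By Lemma 3.4(c) we can take the centres at distance $o(1)$ from $\Gamma$, and the radii are at most $C\sqrt E$. Lemma 2.2(c) gives $\sum r_i^2\le Cb$.

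We claim that for every $\eta>0$ there is $\eta'>0$ such that each $i$ satisfies
$$|\mathcal S_\lambda\cap\Pi^{-1}(5B_i)|\le\eta r_i^2\qquad\text{or}\qquad\int_{\Sigma\cap\Pi^{-1}(B_{r_i/\eta'}(p_i))}\nu_Y^2\ge\eta'r_i^2 .$$
Otherwise we rescale counterexamples with $\eta'\to0$ by $1/r_i$, around the two heights given by Lemma 2.2(a). By Lemma 2.1(a) the limits are sums of planes. Since $\mathfrak e(B_R(p_i))\le\lambda'R^2$ for all $R\ge r_i$, the height function has squared gradient at most $\lambda'<\lambda/10$ on these planes. Varifold convergence then gives the first alternative, which proves the claim.

On a disc of the second kind, the maximal function of the push-forward of $\nu_Y^2\,\Sigma$, restricted to $\{|\zeta|\le\frac14\}$, is at least $c\eta'^3$. These discs hence have total area at most $C_\eta\mathcal N$. With (2.3) and Lemma 2.2(c) we obtain
$$b\le C|\mathcal S_\lambda|\le C\eta b+C_\eta\mathcal N .$$
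A small choice of $\eta$ completes the proof. $\square$

## 7. Estimates near a transversal pair

In this section we prove Lemma 3.2. The hemispheres of $V$ are $H_i=\{\zeta\in\mathbb R_+\tau_i\}$ for $i=1,\dots,4$, where the $\tau_i$ are unit vectors in the $(x_3,x_4)$-plane with $\tau_{i+2}=-\tau_i$. Let $n_i$ be the rotation of $\tau_i$ by a right angle in this plane, and let $\ell_i:=n_i\cdot\zeta$.

**Step 1: the first claim.** By Allard's theorem and interior estimates, $\Sigma$ is a graph with $C^k$ norm $O(\varepsilon)$ over compact subsets of $H_i\setminus\Gamma$.

Let $\chi_i$ be a cut-off function of the direction of $\zeta$, which is $1$ near $\tau_i$ and vanishes near the other $\tau_k$. The function $|\zeta|\chi_i$ is Lipschitz, so (2.1) with $\varphi=|\zeta|^2\chi_i^2\ell_i$ gives
$$\int_\Sigma|\zeta|^2\chi_i^2|\nabla^\Sigma\ell_i|^2\le C\varepsilon^2 .$$
Since $(\nu\cdot\tau_i)^2\le|\nabla^\Sigma\ell_i|^2+\ell_i^2$, we have $|\nu_\zeta|\le C(|\ell_i|+|\zeta||\nabla^\Sigma\ell_i|)$. We use this where $\chi_i=1$. Elsewhere we use $|\nu_\zeta|\le|\zeta|\le C\operatorname{dist}(x,V)$. This gives $\int_\Sigma\nu_\zeta^2\le C\varepsilon^2$.

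**Step 2: following the wings towards $\Gamma$.** From now on $\mathcal N\le C\varepsilon^2$. Let $y$ be the angle of $(x_1,x_2)$. Where $\Sigma$ is a graph over $H_i$ we write it as $\zeta=s\tau_i+v_i(y,s)n_i$. Let $N(y,s)$ be the part of the integral $\mathcal N$ that comes from $\{|y'-y|\le s\}$, and set
$$P(y,s):=\varepsilon+\int_s^1\frac{N(y,s')^{1/2}}{s'^2}\,ds',\qquad Q(y):=\varepsilon+\int_\varepsilon^1\frac{N(y,s')^{1/2}}{s'}\,ds'.$$
As $\int N(y,s)\,dy\le C\varepsilon^2s$, Minkowski's inequality gives
$$\|P(\cdot,s)\|_{L^2}\le C\varepsilon s^{-1/2},\qquad\|Q\|_{L^2}\le C\varepsilon,\qquad Q\le C\varepsilon\log(1/\varepsilon). \tag{7.1}$$

We call $(y,s)$ *good* if, in the ball of radius $4s$ about the point of $\Gamma$ with angle $y$, $\Sigma$ is close to $V$ after rescaling by $1/s$. The closeness is fixed so that Allard's theorem provides four graphs with $|\nabla v_i|\le1$ over $\{|y'-y|\le s,\ s/4\le s'\le2s\}$, and these make up all of $\Sigma$ in the corresponding region.

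Suppose that $(y,s')$ is good for all $s'\in[s,\frac1{10}]$, where $s\ge\varepsilon$. The function $\partial_yv_i$ solves the linearised equation and is bounded by $C|\nu_Y|$. Interior estimates thus give
$$s|\partial_yv_i|+s^2|\nabla\partial_yv_i|\le CN(y,s)^{1/2}\quad\text{at }(y,s).$$
The minimal surface equation then yields $|\partial_s^2v_i|\le C(s^{-2}N^{1/2}+|v_i|+|\partial_sv_i|)$. Integrating inwards from $s=\frac1{10}$, we obtain
$$|\partial_sv_i|\le CP(y,s),\qquad |v_i|+s|\nabla v_i|\le CQ(y). \tag{7.2}$$

We claim that there is $L\ge1$ such that $(y,s)$ is good whenever $LQ(y)\le s\le\frac1{10}$. Otherwise there are pairs $(y,s)$ that are not good, with $Q(y)/s\to0$, while all scales above $2s$ are good. Necessarily $s\to0$. Since $\mathcal N=o(s^2)$, the blow-up limit at scale $s$ is invariant along $\Gamma$. By Lemma 2.1(a) it is a sum of at most two planes. By (7.2) it contains both planes of the blow-up of $V$, so it equals that blow-up. This is a contradiction.

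In particular the four graphs exist for all $y$ down to $s_0:=\varepsilon^{3/4}$. The part of $\Sigma$ in $\{|\zeta|\le2s_0\}$ has mass at most $Cs_0$, and $s_0^3=o(\varepsilon^2)$. So (7.1) and (7.2) give, for every small fixed $\rho>0$,
$$\int_{\Sigma\cap\{|\zeta|\le\rho\}}\operatorname{dist}^2(x,V)\le C\rho\,\varepsilon^2+o(\varepsilon^2). \tag{7.3}$$

Away from $\Gamma$, the functions $v_i/\varepsilon$ converge smoothly to solutions $\bar v_i\in L^2(H_i)$ of $\Delta\bar v_i+2\bar v_i=0$. Their Fourier coefficients in $y$ solve ordinary differential equations that are regular at $s=0$, and so extend smoothly to $s=0$.

**Step 3: the values match.** We fix $M$ and consider the angles $y$ with
$$Q(y)\le M\varepsilon\qquad\text{and}\qquad N(y,\sqrt\varepsilon)\le\varepsilon^{9/4}.$$
The remaining angles have measure at most $C/M^2+o(1)$.

Along any sequence of such angles, the blow-up limit at scale $\varepsilon$ is again a sum of at most two planes. By (7.2) the four wings stay at bounded distance from those of $V$, so these planes are parallel to the planes of $V$. Since $n_{i+2}=-n_i$, it follows that
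$$(v_i+v_{i+2})(y,LM\varepsilon)=o(\varepsilon),$$
uniformly in these $y$. We integrate the first bound in (7.2) from $LM\varepsilon$ to $\rho$ and use (7.1). Letting $j\to\infty$ and then $M\to\infty$, we find
$$\|(\bar v_i+\bar v_{i+2})(\cdot,\rho)\|_{L^2}\le C\rho^{1/2}. \tag{7.4}$$

**Step 4: the derivatives match.** Let $\psi(y)$ be a trigonometric polynomial. Let $\chi(|\zeta|)$ be a cut-off function which is $1$ for $|\zeta|\le\rho$ and $0$ for $|\zeta|\ge2\rho$. We apply (2.1) to the components of $\zeta$, with $\varphi=\psi\chi$, and estimate the three resulting terms.

- We have $|\nabla^\Sigma\zeta\cdot\nabla^\Sigma y|\le C|\nu_Y|$. So the term involving $\psi'$ is at most $C\rho^{1/2}\varepsilon$.
- In $\int_\Sigma\zeta\psi\chi$, the region $\{|\zeta|\le 2s_0\}$ contributes $O(s_0^2)=o(\varepsilon)$. On the graphs the area element is $(1+O(v_i^2+|\nabla v_i|^2))\,dy\,ds$. As $\sum\tau_i=0$, the bounds (7.1) and (7.2) show that this integral is $O(\rho\varepsilon)+o(\varepsilon)$.
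- The term involving $\chi'$ equals $\sum_in_i\iint\psi\chi'(s)(1-s^2)\,\partial_sv_i\,dy\,ds+O_\rho(\varepsilon^2)$, again because $\sum\tau_i=0$.

We divide by $\varepsilon$, and let $j\to\infty$ and then $\rho\to0$. This shows that every Fourier coefficient of $\sum_in_i\,\partial_s\bar v_i$ vanishes at $s=0$. Since $n_1$ and $n_2$ are linearly independent, the coefficients of $\partial_s\bar v_i$ and $\partial_s\bar v_{i+2}$ agree there.

**Step 5: conclusion.** For $i=1,2$, consider the function on the great sphere $H_i\cup H_{i+2}$ that equals $\bar v_i$ on $H_i$ and $-\bar v_{i+2}$ on $H_{i+2}$. By (7.4) and Step 4, each of its Fourier modes solves $\Delta v+2v=0$ on the whole sphere. It is therefore the restriction of a linear function $\ell_i'$.

Let $V'$ be the sum of the two great spheres $\{\ell_i=\varepsilon\ell_i'\}$. Outside $\{|\zeta|\le\rho\}$ the distance from points of $\Sigma$ to $V'$ is $o(\varepsilon)$. Inside it is at most $\operatorname{dist}(x,V)+C\varepsilon$. As $\rho$ is arbitrary, (7.3) gives $\int_\Sigma\operatorname{dist}^2(x,V')=o(\varepsilon^2)$. This completes the proof of Lemma 3.2. $\square$

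## References

[All] W. K. Allard, On the first variation of a varifold, *Ann. of Math.* 95 (1972).

[Alm] F. J. Almgren, *Almgren's big regularity paper*, World Scientific, 2000.

[BMW] S. Becker-Kahn, P. Minter and N. Wickramasekera, Stationary integral varifolds near multiplicity 2 planes, preprint, 2025.

[CS] A. C.-P. Chu and D. Stern, Minimal surface doublings and electrostatics for Schrödinger operators, preprint, 2025.

[DS] C. De Lellis and E. Spadaro, $Q$-valued functions revisited, *Mem. Amer. Math. Soc.* 211 (2011).

[Ka] N. Kapouleas, Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I, *J. Differential Geom.* 106 (2017).

[KM] N. Kapouleas and P. McGrath, Generalizing the linearized doubling approach, I: general theory and new minimal surfaces and self-shrinkers, *Camb. J. Math.* 11 (2023).

[KKMS] M. Karpukhin, R. Kusner, P. McGrath and D. Stern, Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization, arXiv:2402.13121.

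[Ku] R. Kusner, Comparison surfaces for the Willmore problem, *Pacific J. Math.* 138 (1989).

[KLS] E. Kuwert, Y. Li and R. Schätzle, The large genus limit of the infimum of the Willmore energy, *Amer. J. Math.* 132 (2010).

[La] H. B. Lawson, Complete minimal surfaces in $S^3$, *Ann. of Math.* 92 (1970).

[LY] P. Li and S.-T. Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, *Invent. Math.* 69 (1982).

[MN] F. C. Marques and A. Neves, Min-max theory and the Willmore conjecture, *Ann. of Math.* 179 (2014).

[Si1] L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, *Ann. of Math.* 118 (1983).

[Si2] L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, *J. Differential Geom.* 38 (1993).

[St] E. M. Stein, *Harmonic analysis*, Princeton University Press, 1993.

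[W] Free and constrained Willmore minimizers of high genus in the 3-sphere, arXiv:2612.20883.

[WX] P. Wang and Z. Xie, Area gaps for minimal surfaces in spheres, arXiv:2610.28317.

[Wh] B. White, Currents and flat chains associated to varifolds, with an application to mean curvature flow, *Duke Math. J.* 148 (2009).
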